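\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\gen}{gen}
\DeclareMathOperator{\cat}{cat}
\DeclareMathOperator{\Diff}{Diff}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\R}{\mathbf{R}}
\newcommand{\CP}{\mathbf{CP}}

\title{On Ulam widths of homeomorphism and diffeomorphism groups.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{Ulam width} of a simple group is the least $N$ such that, for every nontrivial element $g$, each element is a product of at most $N$ conjugates of $g^{\pm1}$. The problem of computing it goes back to the work of Ulam and von Neumann on groups of homeomorphisms. We determine it, up to a universal factor, for the identity component of the smooth diffeomorphism group of any closed manifold $M$ of dimension at least three: it lies between the Lusternik--Schnirelmann category of $M$ and $96$ times this category. More generally, we determine the width of every conjugacy class up to a universal factor. It is the Schwarz genus of the support, that is, the number of open sets deformable into the support that are needed to cover $M$. This is an analogue for manifolds of the Liebeck--Shalev theorem on finite simple groups. The same results hold for homeomorphism groups of these manifolds outside dimension four. As an application, Tsuboi's metric on conjugacy classes realizes every finite metric space up to a universal additive error.
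\end{abstract}

\section{Introduction.}

Let $G$ be a simple group and $g\in G\setminus\{id\}$. For $f\in G$, write $\|f\|_g$ for the least number of conjugates of $g$ and $g^{-1}$ whose product is $f$. The \emph{width of $g$} and the \emph{Ulam width of $G$} are
$$w(g)=\sup_{f\in G}\|f\|_g,\qquad \mathcal{R}(G)=\sup_{g\neq id}w(g).$$
Ulam and von Neumann \cite{UvN} found a finite bound for the orientation preserving homeomorphisms of the $2$-sphere, and Ulam \cite{Ulam} asked for the best one. The name is due to Hyde and Lodha \cite{HL}, who constructed finitely presented infinite simple groups for which $\mathcal{R}$ is finite but arbitrarily large. For many other groups of dynamical origin it is bounded by a small constant \cite{GG}.

For nonabelian finite simple groups there is a complete answer up to a universal factor: Liebeck and Shalev \cite{LS} proved that $w(g)$ is comparable to $\log|G|/\log|g^G|$. For transformation groups of manifolds, the focus has been on finiteness. Burago, Ivanov and Polterovich \cite{BIP} showed that conjugation invariant norms on $\Diff^\infty_0(M)$ are bounded for spheres and closed $3$-manifolds. Tsuboi \cite{T1,T2} obtained $\mathcal{R}\leq 16n+28$ for closed $n$-manifolds having a handle decomposition with no handle of index $n/2$. He later obtained bounds depending on the manifold in even dimensions $n\geq6$ \cite{T3}. For closed orientable surfaces of positive genus the width is infinite, by Bowden, Hensel and Webb \cite{BHW}.

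In this article we identify what these widths measure. Throughout, $M$ is a closed connected smooth manifold of dimension $n\geq3$, and
$$G=\Diff^r_0(M),\qquad r\in\{0,1,\dots,\infty\},\qquad r\neq n+1,\qquad (r,n)\neq(0,4),$$
is the identity component of its group of $C^r$ diffeomorphisms. The case $r=0$ is that of homeomorphisms. We let $\cat(M)$ be the least number of open sets, each contractible in $M$, that cover $M$. Thus a sphere has category $2$ and the $n$-torus has category $n+1$.

\begin{thm}\label{ulam}
We have $\cat(M)\leq\mathcal{R}(G)\leq96\cat(M)$.
\end{thm}

So the Ulam width is a homotopy invariant of $M$ up to a factor that is independent of the dimension and the regularity. We deduce this from a statement about individual elements, which uses the following form of the genus of Schwarz \cite{Schwarz}.

\begin{definition}
Let $U\subseteq M$ be nonempty and open. An open set $O\subseteq M$ \emph{deforms into $U$} if the inclusion $O\to M$ is homotopic to a map with image in $U$. For $X\subseteq M$, the \emph{genus} $\gen(X,U)$ is the least number of open sets that deform into $U$ and cover $X$.
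\end{definition}

The support $\Supp(f)$ is the open set of points moved by $f$.

\begin{thm}\label{main}
Let $g\in G\setminus\{id\}$ and $U=\Supp(g)$.
\begin{enumerate}
\item If $f\in G$ is joined to the identity by an isotopy supported in a compact set $C$, then
$$\gen(\Supp(f),U)\leq\|f\|_g\leq96\gen(C,U).$$
\item We have $\gen(M,U)-1\leq w(g)\leq96\gen(M,U)$.
\end{enumerate}
\end{thm}

Up to a universal factor, the dynamics of $g$ on its support therefore plays no role. For instance, every element without fixed points has width at most $96$, on every manifold. For projective transformations we recover the order of magnitude that the Liebeck--Shalev theorem gives in $\mathrm{PSL}_{m+1}(q)$.

\begin{cor}\label{projective}
Let $M=\CP^m$ and let $g\in\mathrm{PGL}_{m+1}(\mathbf{C})\leq G$ be nontrivial. Let $s$ be the codimension of a largest eigenspace of $g$. Then the width of $g$ in $G$ satisfies
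$$\lfloor m/s\rfloor\leq w(g)\leq96(\lfloor m/s\rfloor+1).$$
\end{cor}

Tsuboi \cite{T2} introduced the distance $\tau(f,g)=\log\max\{\|f\|_g,\|g\|_f\}$ between nontrivial elements of a simple group. It is a metric once each element is identified with its conjugates and their inverses. Theorem \ref{main} shows that this metric can have any finite shape.

\begin{thm}\label{metric}
For every finite metric space $(S,\sigma)$ there are a manifold $M$ and elements $f_p\in G\setminus\{id\}$, $p\in S$, such that $|\tau(f_p,f_q)-\sigma(p,q)|\leq6$ for all $p,q\in S$.
\end{thm}

\subsection{Some remarks on the proof.}

The lower bounds come from the familiar observation that the support of a product is covered by the supports of its factors. The upper bound has two parts. First we write $f$ as a product of at most twelve elements whose supports can be pushed towards a skeleton $K$ of dimension less than $n/2$, working inside a neighborhood of $C$. Then we show that the genus, which is defined by homotopies, bounds the number of conjugates of $g$ needed to move $K$ off itself.

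Factoring along skeleta and then using displacement is the strategy of \cite{BIP,T1}, and the commutator identities in Lemma \ref{algebra} are taken from there. We need a number of factors that is independent of $M$ and $C$ in all dimensions, so we prove the factorization in full. To pass the middle dimension we borrow an idea from $4$-manifold topology, namely that finger moves can be performed before Whitney moves \cite{Quinn,FQ}.

We have not optimized the constant $96$, and we do not determine the exact widths. The exclusions $r=n+1$ and $(r,n)=(0,4)$ come only from the results quoted in Theorem \ref{perfect} and Lemma \ref{smoothing}. Unlike \cite{HL}, this article does not concern finitely presented groups.

\section{Preliminaries.}

Groups act on the right, with $f^h=h^{-1}fh$ and $[f,h]=f^{-1}h^{-1}fh$. We give $G$ the $C^r$ topology. For an open set $V\subseteq M$, let $G_V\leq G$ consist of the time one maps of isotopies that start at the identity and are supported in a compact subset of $V$. We define $G_V^\infty$ in the same way, using smooth isotopies.

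\subsection{Classical results.}

The next statement is due to Edwards and Kirby for $r=0$ (Theorem 5.1 and the proof of Corollary 1.3 in \cite{EK}). For $r\geq1$ it is elementary; see \cite[Chapter 2]{Banyaga}.

\begin{thm}\label{frag}
Let $C\subseteq M$ be compact and covered by open sets $V_1,\dots,V_s$. Every $u\in G$ that is supported in $C$ and sufficiently close to the identity is a product $u_1\cdots u_s$ with $u_i\in G_{V_i}$. The factors can be chosen to tend to the identity as $u$ does.
\end{thm}

The following is due to Thurston \cite{Thurston} and Mather \cite{Mather} for $r\geq1$. For $r=0$ it follows from Theorem \ref{frag} and \cite{Mather0}.

\begin{thm}\label{perfect}
The group $G_V$ is perfect for every open set $V\subseteq M$.
\end{thm}

\begin{lem}\label{smoothing}
For each $f\in G_V$ there is a compact set $C_0\subseteq V$ such that $f$ is a limit of elements of $G^\infty_{\Int C_0}$.
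\end{lem}

\begin{proof}
By subdividing an isotopy and applying Theorem \ref{frag}, it suffices to approximate $f\in G_B$ by elements of $G_B^\infty$, where $B$ is a coordinate ball with closure in $V$. For $r\geq1$ this is the usual smoothing of isotopies.

Let $r=0$. A compactly supported homeomorphism of $B$ is a uniform limit of compactly supported smooth diffeomorphisms, by \cite{Munkres} for $n=3$ and \cite{Muller} for $n\geq5$. Let $h$ be such a diffeomorphism. Conjugating it by homotheties gives a smooth isotopy from $h$ to a diffeomorphism $h'$ with arbitrarily small support. Then $h(h')^{-1}$ lies in $G_B^\infty$ and is close to $h$.
\end{proof}

We also use the Smale--Hirsch theorem in codimension zero \cite{Phillips}.

\begin{thm}\label{immersions}
Let $O$ and $X$ be $n$-manifolds without boundary, where $O$ has no compact component. Differentiation gives a bijection between regular homotopy classes of immersions $O\to X$ and homotopy classes of bundle maps $TO\to TX$ that are isomorphisms on all fibers.
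\end{thm}

\subsection{General position.}

For a subset $A$ of a manifold, $\dim A\leq j$ means that $A$ is covered by countably many smooth images of $\R^j$.

\begin{lem}\label{gp}
Let $\Phi:X\times E\to Y$ be a smooth map of manifolds such that each $\Phi(x,\cdot)$ is a submersion. If $A\subseteq X$ and $B\subseteq Y$ satisfy $\dim A+\dim B<\dim Y$, then $\Phi(A,u)\cap B=\emptyset$ for almost all $u\in E$.

In particular, let $A,B\subseteq M$ with $A$ compact and $\dim A+\dim B<n$, and let $V$ be an open neighborhood of $A$. Then there are $h\in G_V^\infty$ arbitrarily close to the identity with $A\cdot h\cap B=\emptyset$.
\end{lem}

\begin{proof}
Let $\alpha:\R^i\to X$ and $\beta:\R^j\to Y$ be smooth, with $i+j<\dim Y$. The solutions $(x,y,u)$ of $\Phi(\alpha(x),u)=\beta(y)$ form a manifold of dimension less than $\dim E$, so they project to a null set in $E$. For the last statement, use small time flows of finitely many vector fields that are compactly supported in $V$ and span the tangent spaces near $A$.
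\end{proof}

\subsection{Displacement and commutators.}

\begin{lem}\label{algebra}
Let $B\subseteq R\subseteq M$ be open sets.
\begin{enumerate}
\item If $t\in G_R$ and the sets $B\cdot t^i$, $i\geq0$, are pairwise disjoint, then every element of $G_B$ is a product of two commutators in $G_R$.
\item If $\theta\in G$ and $B\cdot\theta\cap B=\emptyset$, then every commutator in $G_B$ is a product of four conjugates of $\theta^{\pm1}$.
\end{enumerate}
\end{lem}

\begin{proof}
{\bf Part $(1)$}. By Theorem \ref{perfect}, an element $a\in G_B$ is a product $c_1\cdots c_l$ of commutators in $G_B$. The groups $(G_B)^{t^i}$ commute with each other. Putting $\gamma=\prod_{i=1}^l(c_i\cdots c_l)^{t^{i-1}}$, we get
$$a=\Big(\prod_{i=1}^lc_i^{t^i}\Big)\cdot\big(\gamma(\gamma^t)^{-1}\big),$$
and each of the two factors is a single commutator.

{\bf Part $(2)$}. For $a,b\in G_B$, the element $b^\theta$ commutes with $a$ and $b$. Hence $[a,b]=[a,[\theta,b]]$, where $[\theta,b]=\theta^{-1}\theta^b$.
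\end{proof}

\section{Thin sets.}\label{thinsection}

In this section and the next two, $N\subseteq M$ is a compact smooth submanifold of codimension zero, possibly $M$ itself, and $V=\Int N$. We fix
$$d=\lfloor(n-1)/2\rfloor,\qquad e=\lfloor n/2\rfloor.$$
Note that $d\geq1$, $2d<n$ and $d+e=n-1$.

Choose a Morse function on $N$ that takes the value $i$ at critical points of index $i$ and has $\partial N$ as its regular level $n+1$ (see \cite{Milnor}). Let $\psi_t$ be a descending gradient flow, rescaled to be complete on $V$. A critical point of index $i$ has a descending cell of dimension $i$ and an ascending cell of dimension $n-i$. Let $K_j$ and $L_j$ be the unions of the descending and ascending cells, respectively, of dimension at most $j$. Put
$$K=K_d,\qquad L=L_e,\qquad R=V\setminus L.$$
Thus $R$ is the set of points that flow to a critical point of index at most $d$, and $K\subseteq R$. We use the following standard properties.
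\begin{itemize}
\item $K_j$ is compact, $L_j$ is closed in $V$, and $L_j\setminus L_{j-1}$ is a submanifold of dimension $j$.
\item As $t\to\infty$, the flow carries each compact subset of $R$ into any given neighborhood of $K$.
\item As $t\to\infty$, it contracts each compact subset of $L_j\setminus L_{j-1}$ to a finite set. The same holds for $K_j\setminus K_{j-1}$ as $t\to-\infty$.
\end{itemize}
On a given compact set, $\psi_t$ agrees with an element of $G_V^\infty$, obtained by cutting off the vector field. If the set lies in $R$, this element can be taken in $G_R^\infty$.

\begin{definition}
A compact set $Y\subseteq V$ is \emph{thin} if $Y\cdot h\subseteq R$ for some $h\in G_V^\infty$. An element of $G$ is \emph{thin} if it is joined to the identity by an isotopy supported in a thin set.
\end{definition}

Thinness is invariant under $G_V^\infty$, and every thin set has a thin compact neighborhood.

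\begin{lem}\label{thin}
The following sets are thin:
\begin{enumerate}
\item The union of a thin set and a compact subset of $V$ of dimension at most $d$.
\item Any compact subset of $L_e\setminus L_{e-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
{\bf Part $(1)$}. Move the thin set into $R$. Since $d+e<n$, Lemma \ref{gp} moves the other set off $L$ by a perturbation so small that the first set stays in $R$.

{\bf Part $(2)$}. Finite sets are thin by part $(1)$, and the flow carries the given set into a thin neighborhood of a finite set.
\end{proof}

\begin{lem}\label{eight}
Suppose that $\theta\in G$ and $K\cdot\theta\cap K=\emptyset$. Then every thin element is a product of eight conjugates of $\theta^{\pm1}$.
\end{lem}

\begin{proof}
Let $Z\subseteq R$ be a compact neighborhood of $K$. Since $2d<n$, there is an $h\in G^\infty_{\Int Z}$ with $K\cdot h\cap K=\emptyset$. By pushing $Z$ close to $K$ and then applying $h$, we obtain $t\in G_R^\infty$ with $Z\cdot t\subseteq Z\setminus K$. Then $B=(\Int Z)\setminus(Z\cdot t)$ is an open neighborhood of $K$. As $B\cdot t^i\subseteq Z\cdot t$ for $i\geq1$, the sets $B\cdot t^i$ are pairwise disjoint.

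A thin element is conjugate into $G_B$. By Lemma \ref{algebra}(1), it is therefore conjugate to a product of two commutators in $G_R$. A further conjugation moves the four entries into $G_D$, where $D$ is an open neighborhood of $K$ with $D\cdot\theta\cap D=\emptyset$. Now apply Lemma \ref{algebra}(2).
\end{proof}

\section{Finger moves.}

Let $W\subseteq V$ be open and let $P,Q$ be closed subsets of $W$. We treat two cases together.
\begin{enumerate}
\item[(I)] The sets $P$ and $Q$ are disjoint. They are finite unions of submanifolds of dimension at most $d$ and at most $e$, respectively. The pieces of dimension $d$ in $P$ form a submanifold $P^\circ$ that is open in $P$, and likewise the pieces of dimension $e$ in $Q$ form $Q^\circ$.
\item[(II)] The dimension $n$ is even, and $P=P^\circ$ and $Q=Q^\circ$ are transverse submanifolds of dimension $n/2$ whose compact subsets are thin.
\end{enumerate}
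In case (I), ``transverse'' will mean disjoint, and we put $H_P=G^\infty_{W\setminus P}$. In case (II), let $H_P\leq G_W^\infty$ consist of the time one maps of compactly supported smooth isotopies that preserve $P$ at all times. Define $H_Q$ in the same way. Our goal in this section is the following.

\begin{prop}\label{fourfactors}
Every $f\in G_W^\infty$ can be written as $f=axby$, where $a\in H_P$, $b\in H_Q$, and $x,y$ are thin.
\end{prop}

Let $\mathcal{T}$ be the set of $f\in G_W^\infty$ such that $P\cdot f$ is transverse to $Q$. It contains the identity. All paths in $G_W^\infty$ will be smooth and compactly supported. The path components of $\mathcal{T}$ are called \emph{chambers}.

\begin{lem}\label{chamber}
The chamber of $f\in\mathcal{T}$ is $H_PfH_Q$.
\end{lem}

\begin{proof}
The double coset is path connected and lies in $\mathcal{T}$. Conversely, let $f_t$ be a path in $\mathcal{T}$ starting at $f$. Its generating vector field $X_t$ is supported in a compact set $C$.

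In case (I), the compact set $C\cap\bigcup_tP\cdot f_t$ misses $Q$. Multiply $X_t$ by a function equal to $1$ near this set and to $0$ near $C\cap Q$. The resulting flow $b_t$ lies in $H_Q$, and $fb_t$ agrees with $f_t$ on a neighborhood of $P$ for all $t$.

In case (II), choose a compactly supported field $X_t'$ that is tangent to $Q$ and such that $X_t'-X_t$ is tangent to $P\cdot f_t$. Such fields exist locally by transversality, the zero field works outside $C$, and a partition of unity glues the local choices. The flow $b_t$ of $X'_t$ lies in $H_Q$ and satisfies $P\cdot fb_t=P\cdot f_t$.

In both cases $f_tb_t^{-1}f^{-1}\in H_P$.
\end{proof}

\subsection{Fingers commute.}

\begin{definition}
A \emph{finger} at $f\in\mathcal{T}$ consists of a smooth compact arc $\alpha\subseteq W$ and a path $x_s\in G_W^\infty$, $0<s\leq s_0$, such that:
\begin{enumerate}
\item $\alpha$ meets $(P\cdot f)\cup Q$ in a finite subset of $((P^\circ\cdot f)\setminus Q)\cup(Q^\circ\setminus(P\cdot f))$.
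\item For every open neighborhood $O$ of $\alpha$, we have $x_s\in G_O^\infty$ for all small $s$.
\item $fx_s\in\mathcal{T}$ for all $s$.
\end{enumerate}
We then write $\mathcal{C}\to\mathcal{C}'$, where $\mathcal{C}$ is the chamber of $f$ and $\mathcal{C}'$ is the chamber containing all the $fx_s$.
\end{definition}

If $a\in H_P$ and $b\in H_Q$, then $(\alpha\cdot b,x_s^b)$ is a finger at $afb$ that leads to the same chamber. So by Lemma \ref{chamber}, an arrow $\mathcal{C}\to\mathcal{C}'$ is realized by a finger at \emph{every} element of $\mathcal{C}$.

\begin{lem}\label{diamond}
If $\mathcal{C}\to\mathcal{C}_1$ and $\mathcal{C}\to\mathcal{C}_2$, then there is a chamber $\mathcal{D}$ with $\mathcal{C}_1\to\mathcal{D}$ and $\mathcal{C}_2\to\mathcal{D}$.
\end{lem}

\begin{proof}
Realize the two arrows by fingers $(\alpha,x_s)$ and $(\alpha',x_s')$ at the same $f\in\mathcal{C}$. Let $k_t$ be a path starting at the identity that preserves $P\cdot f$, $Q$ and their top dimensional parts. Then $fx_s^{k_t}\in\mathcal{T}$ for all $t$, so we may replace the first finger by $(\alpha\cdot k_1,x_s^{k_1})$.

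We use this freedom to make the arcs disjoint. Since $P^\circ$ and $Q^\circ$ have positive dimension, we can slide the finitely many points of $\alpha\cap((P\cdot f)\cup Q)$ off $\alpha'$. The set $\alpha\cap\alpha'$ is then a compact subset of the open set $W\setminus((P\cdot f)\cup Q)$. As $n\geq3$, a small perturbation supported in this open set removes it.

For all small $s,s'$, the elements $x_s$ and $x'_{s'}$ are now supported in disjoint neighborhoods of the two arcs. They commute, and $fx_sx'_{s'}\in\mathcal{T}$ because transversality is a local condition. Let $\mathcal{D}$ be the chamber containing these products. After shortening their parameter intervals, $(\alpha',x')$ is a finger at $fx_s$ and $(\alpha,x)$ is a finger at $fx'_{s'}$. Both lead to $\mathcal{D}$.
\end{proof}

\subsection{Passing between chambers.}

\begin{lem}\label{zigzag}
Any two chambers are joined by a finite sequence of arrows, each traversed forwards or backwards.
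\end{lem}

\begin{proof}
Join the chambers by a path $f_t$ in $G_W^\infty$. By the multijet transversality theorem \cite{GoGu}, after a small perturbation fixing the endpoints we may assume the following. The path leaves $\mathcal{T}$ at only finitely many times, and at each of them transversality fails at a single point. This point lies in $(P^\circ\cdot f_t)\cap Q^\circ$, and the two tangent spaces there span a hyperplane. In case (II), the contact along the common tangent line is quadratic. Indeed, each other possibility has codimension at least two: meeting a lower dimensional piece, a further drop in rank, degenerate contact, or failure at two points.

Let $t_0$ be an exceptional time and $f=f_{t_0}$. There is a chart around the exceptional point, with coordinates $(u,y,z,v)$, in which
$$Q=\{z=0,\ v=0\},\qquad P\cdot f=\{y=0,\ v=u^2\}.$$
In case (II) we have $u,v\in\R$ and $y,z\in\R^{n/2-1}$. In case (I) we have $y\in\R^e$ and $z\in\R^d$, while $u$ is absent and should be read as $0$.

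To get this chart, first straighten $Q$ and write $P\cdot f$ as a graph $y=\eta(u,z)$, $v=\omega(u,z)$. Then replace $y$ by $y-\eta(u,z)$ and $v$ by $v-\omega(u,z)+\omega(u,0)$. In case (II), apply the Morse lemma to $\omega(u,0)$, changing the sign of $v$ if needed. After rescaling, the chart contains the box of radius $2$.

Let $X=\rho\,\partial_v$, where $0\leq\rho\leq1$ is supported in this box and equals $1$ on the unit box. Let $\varphi_c$ be the flow of $X$ and put $\delta=1/100$. For $t$ near $t_0$, the part of $P\cdot f_t$ near the origin is a graph over $(u,z)$. Along $z=0$ its $v$-coordinate has a minimum $\mu(t)$, with $\mu(t_0)=0$. In case (II) this coordinate has positive second derivative in $u$. Therefore, for $t$ near $t_0$ and $|c|\leq\delta$,
$$f_t\varphi_c\in\mathcal{T}\iff\mu(t)+c\neq0.$$
By varying first $c$ and then $t$, we see that for $t\neq t_0$ near $t_0$ the element $f_t$ lies in the chamber of $f\varphi_\delta$ or of $f\varphi_{-\delta}$. It remains to find a finger from the first of these to the second.

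Let $\beta$ be a smooth even function that is supported in $[-1,1]$, equals $1$ near $0$, and is nonincreasing on $[0,\infty)$. Let $0\leq\chi\leq1$ be smooth, supported in $[-3\delta,3\delta]$ and equal to $1$ on $[-2\delta,2\delta]$. For $0<s\leq\sqrt\delta$, define
$$Y_s=\beta(u/s)\beta(|y|/s)\beta(|z|/s)\chi(v)\,\partial_v,\qquad \alpha=\{u=y=z=0,\ |v|\leq3\delta\}.$$
For $\lambda\in[0,1]$, let $x_{s,\lambda}$ be the time $-2\delta$ map of $(1-\lambda)Y_s+\lambda X$.

Within the chart, $P\cdot f\varphi_\delta x_{s,\lambda}$ can meet $Q$ only where $z=0$ and $|u|<1/2$. There its $v$-coordinate is
$$u^2+\delta-2\delta\big((1-\lambda)\beta(u/s)+\lambda\big).$$
This function equals $-\delta$ at $u=0$ and has nonzero derivative for $u\neq0$. Hence $f\varphi_\delta x_{s,\lambda}\in\mathcal{T}$ for all $s$ and $\lambda$. It follows that $(\alpha,x_{s,0})$ is a finger at $f\varphi_\delta$, and that it leads to the chamber of $f\varphi_\delta x_{s,1}=f\varphi_{-\delta}$.
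\end{proof}

\begin{proof}[Proof of Proposition \ref{fourfactors}]
The points at which $P\cdot f$ is not transverse to $Q$ form a compact subset of $P\cdot f$. This set is thin, by Lemma \ref{thin}(1) in case (I) and by hypothesis in case (II). A small generic perturbation in a thin neighborhood of it gives a thin element $y_0\in G_W^\infty$ with $fy_0\in\mathcal{T}$.

By Lemma \ref{zigzag}, the chambers of $id$ and $fy_0$ are joined by a sequence of arrows. Lemma \ref{diamond} lets us replace a backward step followed by a forward step with a forward step followed by a backward step. After finitely many replacements, all forward steps come first. So there is a chamber $\mathcal{D}$ that can be reached by forward steps both from $id$ and from $fy_0$.

{\bf Claim}: Suppose that $h,x\in G_W^\infty$, that $x$ is thin, and that $hx\in\mathcal{C}$. If $\mathcal{C}\to\mathcal{C}'$, then there is a thin $x'\in G_W^\infty$ with $hx'\in\mathcal{C}'$.

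{\bf Proof of claim}: Let $Y$ be a thin set supporting an isotopy from $id$ to $x$. Choose a finger $(\alpha,x_s)$ at $hx$ that leads to $\mathcal{C}'$. Since $d\geq1$, the set $Y\cup\alpha$ is thin by Lemma \ref{thin}(1), so it has a thin neighborhood. Thus $x'=xx_s$ is thin for small $s$.

Applying the claim repeatedly, we find thin elements $x,y$ with $x\in\mathcal{D}$ and $fy\in\mathcal{D}$. By Lemma \ref{chamber}, $fy=axb$ with $a\in H_P$ and $b\in H_Q$. The element $y^{-1}$ is also thin, so $f=axby^{-1}$ has the required form.
\end{proof}

\section{Factorization into thin elements.}

\begin{prop}\label{factorization}
Every $f\in G_V$ is a product of six thin elements if $n$ is odd, and of twelve thin elements if $n$ is even.
\end{prop}

\begin{proof}
Let $C_0$ be given by Lemma \ref{smoothing}, and put $W_0=\Int C_0$. Choose $h\in G_V^\infty$ so that the cells of $L$ and $L'=L\cdot h$ are transverse at all points of $C_0$. Every element of $G_{V\setminus L}$ or of $G_{V\setminus L'}$ is thin.

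{\bf Case $1$}: $n$ is odd. Here $d=e$ and $L\cap L'\cap C_0=\emptyset$. Write $f=f_1u$, where $f_1\in G^\infty_{W_0}$ and $u$ is supported in $C_0$ and close to the identity. Theorem \ref{frag}, applied to $V\setminus L$ and $V\setminus L'$, writes $u$ as a product of two thin elements. Case (I) of Proposition \ref{fourfactors}, with $P=L\cap W_0$ and $Q=L'\cap W_0$, writes $f_1$ as a product of four.

{\bf Case $2$}: $n$ is even. Here $d=e-1$. The set $L\cap L'\cap C_0$ has dimension zero and lies in the top dimensional cells of both $L$ and $L'$. Put $A=L_d\cup(L_d\cdot h)$. By Lemma \ref{gp}, there is a translate $L''$ of $L$ under $G_V^\infty$ that misses the compact set $(A\cup(L\cap L'))\cap C_0$. The complements of $L$, $L'$ and $L''$ in $V$ cover $C_0$. As before, we can write $f=f_1u$, where $f_1\in G^\infty_{W_0}$ and $u$ is now a product of three thin elements.

Apply case (I) of Proposition \ref{fourfactors} in $W_0$, with $P=A\cap W_0$ and $Q=L''\cap W_0$. This writes $f_1$ as the product of an element $f_2\in G_W^\infty$, where $W=W_0\setminus A$, and three thin elements.

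Next apply case (II) in $W$, with $P=L\cap W$ and $Q=L'\cap W$. Its hypotheses hold by Lemma \ref{thin}(2). We obtain $f_2=axby$ with $x,y$ thin. It suffices to show that $a$ and $b$ are each a product of two thin elements, since the total is then $3+3+6=12$.

Let $a_t$ be an isotopy from $id$ to $a$ that preserves $P$ and is supported in a compact set $C_1\subseteq W$. Cut off its generating field so that the result is supported in a thin neighborhood of $P\cap C_1$ in $W$ and is unchanged near $P$. The resulting flow $a_t'$ consists of thin elements. Since $P$ is invariant, $a_t'$ agrees with $a_t$ on a neighborhood of $P$ for all $t$. Hence $a(a_1')^{-1}\in G_{W\setminus P}\leq G_{V\setminus L}$ is thin too. The same argument applies to $b$, with $L'$ in place of $L$.
\end{proof}

\section{Upper bounds from the genus.}

In view of Lemma \ref{eight} and Proposition \ref{factorization}, it remains to displace $K$ using few conjugates of $g$. We first turn the homotopies in the definition of the genus into ambient isotopies.

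\begin{lem}\label{engulf}
Suppose that the open set $O$ deforms into $U$, and that $A\subseteq O$ is compact with $\dim A\leq e-1$. Then $A\cdot h\subseteq U$ for some $h\in G_M^\infty$.
\end{lem}

\begin{proof}
If $O=M$, then $U=M$ by the mod $2$ degree, and there is nothing to prove. Otherwise $O$ has no compact component. Lift the deformation to a homotopy of fiberwise isomorphisms $TO\to TM$ that starts at the differential of the inclusion. It ends with a bundle map to $TU$. Apply Theorem \ref{immersions} first with target $U$ and then with target $M$. We obtain a smooth family of immersions $F_t:O\to M$ such that $F_0$ is the inclusion and $F_1(O)\subseteq U$.

We perturb this family to make it injective on $A$ at all times. Fix a Riemannian metric and a compact neighborhood $Z\subseteq O$ of $A$. For some $\varepsilon>0$, the map $F_t$ is injective on $Z$ whenever $t\leq\varepsilon$, and no $F_t$ identifies distinct points of $Z$ at distance at most $2\varepsilon$.

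Choose finitely many compactly supported vector fields on $O$ whose values span $T_xM\oplus T_yM$ for all $x,y\in A$ at distance at least $\varepsilon$. Let $\xi_u$ be the composition of their flows, with times given by the coordinates of a small vector $u$. Put $F_t^u=F_t\circ\xi_{tu}$. For such $x,y$ and for $t\geq\varepsilon$, the map
$$u\longmapsto(F_t^u(x),F_t^u(y))\in M\times M$$
is a submersion near $0$. By compactness, this holds on a neighborhood of $0$ independent of $(x,y,t)$.

The set of these triples $(x,y,t)$ has dimension at most $2(e-1)+1<n$, and the diagonal of $M\times M$ has codimension $n$. So Lemma \ref{gp} gives an arbitrarily small $u$ for which no coincidence occurs among them. By the choice of $\varepsilon$, every $F_t^u$ is then injective on $A$.

The map $(x,t)\mapsto(F_t^u(x),t)$ is therefore an embedding on a neighborhood of $A\times[0,1]$. Cutting off its velocity field gives an ambient isotopy that agrees with $F_t^u$ on $A$. Its time one map is the required $h$.
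\end{proof}

\begin{lem}\label{displace}
Let $A\subseteq M$ be compact with $\dim A\leq d$. Suppose that $g_1,\dots,g_l\in G$ satisfy $A\subseteq\bigcup_j\Supp(g_j)$. Then there are $u_1,\dots,u_l\in G$ such that $\theta=g_1^{u_1}\cdots g_l^{u_l}$ satisfies $A\cdot\theta\cap A=\emptyset$.
\end{lem}

\begin{proof}
For $x\in A$, let $j$ be the first index such that $g_j$ moves $x$. Then $x$ has a compact neighborhood $B$ in $A$ with
\begin{equation}\label{apart}
(B\cdot g_1\cdots g_{j-1})\cap(B\cdot g_1\cdots g_j)=\emptyset.
\end{equation}
Cover $A$ by finitely many such sets $B$. We will show that, given one of them, conjugating $g_j$ by an element arbitrarily close to the identity achieves
\begin{equation}\label{goal}
(B\cdot g_1\cdots g_l)\cap A=\emptyset.
\end{equation}
Conditions \eqref{apart} and \eqref{goal} are both stable under small perturbations of the tuple. So we can treat the finitely many sets in turn, and this proves the lemma.

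Put $h=g_1\cdots g_j$ and $h'=g_{j+1}\cdots g_l$. Since $2d<n$, Lemmas \ref{smoothing} and \ref{gp} give a smooth $s\in G$ arbitrarily close to $hh'$ with $B\cdot s\cap A=\emptyset$. Then $v=h^{-1}s(h')^{-1}$ is arbitrarily close to the identity, and $B\cdot hvh'$ misses $A$.

By \eqref{apart}, the complements of $B\cdot h$ and of $B\cdot g_1\cdots g_{j-1}$ cover $M$. Theorem \ref{frag} gives $v=u'u$, where $u'$ fixes $B\cdot h$ pointwise, $u$ fixes $B\cdot g_1\cdots g_{j-1}$ pointwise, and $u$ is close to the identity. Thus
$$B\cdot g_1\cdots g_{j-1}g_j^uh'=B\cdot huh'=B\cdot hvh',$$
which misses $A$.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem \ref{main}]
Part $(2)$ is the case $C=M$ of part $(1)$. Assume that $f\neq id$, let $k=\gen(C,U)\geq1$, and cover $C$ by open sets $O_1,\dots,O_k$ that deform into $U$. Choose a compact smooth submanifold $N$ of codimension zero with
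$$C\subseteq V=\Int N\subseteq N\subseteq O_1\cup\dots\cup O_k.$$
Then $f\in G_V$. We use the notation of Section \ref{thinsection}.

Write $K_{e-1}=A_1\cup\dots\cup A_k$ with $A_j\subseteq O_j$ compact. Lemma \ref{engulf} gives $h_j$ with $A_j\cdot h_j\subseteq U$. The supports of the $k$ conjugates $h_jgh_j^{-1}$ therefore cover $K_{e-1}$. If $n$ is even, they cover $K=K_{e-1}$, and we put $l=k$.

If $n$ is odd, the part of $K$ left uncovered is a compact subset of $K_d\setminus K_{d-1}$. The flow contracts it to a finite set, and any finite set can be moved into $U$ by an isotopy of $M$. So one more conjugate of $g$ completes the cover, and we put $l=k+1$.

By Lemma \ref{displace}, some product $\theta$ of $l$ conjugates of $g$ moves $K$ off itself. By Lemma \ref{eight}, every thin element $a$ satisfies $\|a\|_g\leq8l$. Finally, Proposition \ref{factorization} gives $\|f\|_g\leq12\cdot8k=96k$ if $n$ is even, and $\|f\|_g\leq6\cdot8(k+1)\leq96k$ if $n$ is odd.
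\end{proof}

\section{Lower bounds on $w(g)$ and $\mathcal{R}(G)$.}

\begin{proof}[Proof of the lower bounds in Theorem \ref{main}]
If $f$ is a product of $k$ conjugates of $g^{\pm1}$, then $\Supp(f)$ is covered by $k$ sets of the form $U\cdot h$ with $h\in G$. Each of these deforms into $U$, because $h$ is isotopic to the identity. This proves the bound in part $(1)$.

For part $(2)$, let $f_0$ be the time one map of the gradient flow of a Morse function on $M$. Its fixed set is finite, so it lies in a disjoint union of small open balls. This union deforms into $U$. Hence
$$\gen(M,U)\leq\gen(\Supp(f_0),U)+1\leq w(g)+1.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{ulam}]
A set that is contractible in $M$ deforms into every nonempty open set. So the upper bound follows from Theorem \ref{main}.

For the lower bound, take $g\neq id$ with compact support in an open coordinate ball $B$. Suppose that the element $f_0$ above is a product of $k$ conjugates of $g^{\pm1}$. Since $\Supp(f_0)$ is dense, the closures of their supports cover $M$. Thus $k$ translates of $B$ cover $M$, and $k\geq\cat(M)$.
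\end{proof}

\section{Projective transformations and the Tsuboi metric.}

We compute the genus with the usual cup product estimate. Suppose that a cohomology class $\zeta$ of $M$ vanishes on $U$. Then it vanishes on every open set that deforms into $U$, so $\zeta^k$ vanishes on a union of $k$ such sets. In particular:
\begin{equation}\label{cup}
\zeta|_U=0\ \text{ and }\ \zeta^k|_X\neq0\quad\Longrightarrow\quad\gen(X,U)>k.
\end{equation}

\begin{proof}[Proof of Corollary \ref{projective}]
The fixed set of $g$ is a finite union of linear subspaces of complex codimension at least $s$. If $ks>m$, then $k$ generic projective translates of it have empty intersection. So $\gen(M,\Supp(g))\leq\lfloor m/s\rfloor+1$.

On the other hand, $\Supp(g)$ lies in the complement of a subspace of codimension $s$. This complement retracts by deformation onto a copy of $\CP^{s-1}$, so the $s$-th power of the hyperplane class vanishes on $\Supp(g)$. By \eqref{cup}, the genus equals $\lfloor m/s\rfloor+1$. Now apply Theorem \ref{main}(2).
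\end{proof}

The two sides of Theorem \ref{main}(1) agree up to the factor $96$ for the following elements.

\begin{lem}\label{tame}
Let $C\neq M$ be a nonempty compact smooth submanifold of codimension zero. There is an $f_C\in G$ with $\Supp(f_C)=\Int C$ such that, for all $g\neq id$,
$$\gen(C,\Supp(g))\leq\|f_C\|_g\leq96\gen(C,\Supp(g)).$$
\end{lem}

\begin{proof}
Choose a Morse function on $M$ and move its critical points outside $C$ by a diffeomorphism. Multiply its gradient by a smooth nonnegative function that is positive exactly on $\Int C$, and let $f_C$ be the time one map. The Morse function strictly increases along orbits in $\Int C$, so $\Supp(f_C)=\Int C$. An ambient isotopy pushes $C$ into its interior, so these two sets have the same genus. Now apply Theorem \ref{main}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{metric}]
For $i,p\in S$, put $b_i(p)=\lceil\exp\sigma(i,p)\rceil$. Choose $m\geq3$ with $r\neq2m+1$ and $m\geq b_i(p)$ for all $i,p$. Let $M$ be a connected sum of copies of $\CP^m$ indexed by $S$, formed away from a hyperplane in each copy.

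In the $i$-th hyperplane choose a linear subspace $\CP^{b_i(p)-1}$. Let $C_p$ be a closed tubular neighborhood of the disjoint union of these subspaces, and put $f_p=f_{C_p}$. We claim that
$$\gen(C_p,\Int C_q)=\max_{i\in S}\left\lceil\frac{b_i(p)}{b_i(q)}\right\rceil.$$
The lower bound follows from \eqref{cup}, applied to the $b_i(q)$-th power of the hyperplane class of the $i$-th summand.

For the upper bound, divide the homogeneous coordinates of $\CP^{b_i(p)-1}$ into $\lceil b_i(p)/b_i(q)\rceil$ blocks of size at most $b_i(q)$. The set on which a given block is nonzero retracts by deformation onto a linear subspace of dimension less than $b_i(q)$. This subspace can be moved into $\CP^{b_i(q)-1}$ within the hyperplane. Pull these open sets back to a slightly larger open tubular neighborhood, and take disjoint unions across the summands. This proves the claim.

Now $\max_i|\sigma(i,p)-\sigma(i,q)|=\sigma(p,q)$. Hence $\max_i|\log b_i(p)-\log b_i(q)|$ differs from $\sigma(p,q)$ by at most $\log2$. Rounding up a ratio that is at least $1$ increases it by a factor of at most $2$. So Lemma \ref{tame} gives
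$$-\log2\leq\tau(f_p,f_q)-\sigma(p,q)\leq\log(2\cdot2\cdot96)<6.\qedhere$$
\end{proof}

\end{document}
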